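\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,geometry,hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{exa*}{Example}
\newtheorem*{rem*}{Remark}

\newcommand{\IR}{\mathbb{R}}
\DeclareMathOperator{\IE}{\mathbb{E}}
\DeclareMathOperator{\IP}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\skal{\langle}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\FOC}{\mathrm{FOC}}
\numberwithin{equation}{section}

\title[First order implies higher order concentration]{First Order Concentration Implies Higher Order Concentration}
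\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that higher order concentration of measure follows from first order concentration, with no functional inequality. If functions with bounded discrete gradient are sub-Gaussian under a measure on the cube, then the moments and tails of every multilinear polynomial are dominated by those of an explicit polynomial in independent signs, with constants independent of the dimension. This gives, in every degree, the reduction to Rademacher chaos asked for by Adamczak, Kotowski, Polaczyk and Strzelecki. For Ising models with bounded interactions and fields, the reverse moment inequality holds at every temperature. The hypothesis cannot be weakened to the bounded differences inequality: for polynomials of degree $d$ with bounded coefficients, the latter costs a factor of exactly $(\log n)^{(d-1)/2}$. The main tool is a general principle which turns concentration with respect to an $L^p$-centroid body into a decoupling inequality for all polynomials.
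\end{abstract}

\maketitle

\section{Introduction}

Let $X=(X_1,\ldots,X_n)$ be a vector of possibly dependent random variables. First order concentration results control the fluctuations of $f(X)$ when the gradient of $f$ is bounded. Higher order results treat functions, such as polynomials, whose gradient is usually small but sometimes very large. G\"otze, Sambale and Sinulis \cite{GSS18} proved such results for weakly dependent variables by iterating a moment inequality derived from a logarithmic Sobolev inequality. The dimension-free bounds of \cite{AW15,ABW17,AKPS19,GSS21,APS22} likewise start from an inequality of Sobolev type. Such an inequality is much stronger than concentration, since it forces the associated dynamics to mix rapidly. The purpose of this article is to show that it is not needed, and that an argument without it gives sharper bounds.

We write $\abs{\cdot}$ for the Euclidean norm, $\abs{\cdot}_\infty$ for the maximum norm and $\norm{\cdot}_p$ for the $L^p$ norm of a random variable. The letter $C$ denotes absolute constants and $C_d,c_d$ denote positive constants depending on $d$ only. Their values may change from line to line. For a $k$-tensor $T$ let
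\[
T[z^1,\ldots,z^k]=\sum_{i_1,\ldots,i_k}T_{i_1\ldots i_k}z^1_{i_1}\cdots z^k_{i_k}.
\]
Throughout, $\eps,\eps^1,\eps^2,\ldots$ are uniformly distributed on $\{-1,1\}^n$, independent of each other and of everything else.

A polynomial is \emph{multilinear} if it is affine in each variable. Every function $g$ on $\{-1,1\}^n$ has a unique multilinear extension, and $2\abs{\partial_i g(x)}$ is the absolute change of $g$ when the $i$-th sign of $x$ is flipped. We say that a random vector $X$ in $[-1,1]^n$ satisfies \emph{first order concentration} with constant $\sigma\ge1$ (in short: $\FOC(\sigma)$) if
\begin{equation}\label{eq:FOC}
\norm{g(X)-\IE g(X)}_q\le\sigma\sqrt q\,\max_{x\in\{-1,1\}^n}\abs{\nabla g(x)}
\end{equation}
for all multilinear $g$ and all $q\ge2$. For spins, this is the case $d=1$ of \cite[Theorem 1.2]{GSS18}. It follows from approximate tensorization of entropy, and from the logarithmic Sobolev inequality or its modified version for the Gibbs sampler (Lemma \ref{lem:herbst}). It also holds for measures whose Gibbs sampler mixes exponentially slowly, see section \ref{sec:ising}.

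We begin with the results on the cube. The general principles behind them are stated in section \ref{sec:general}.

\subsection{The cube and the Ising model}
To a multilinear polynomial $f$ we associate the polynomial
\[
f^\sharp(x)\coloneqq\IE f(X+x)-\IE f(X)=\sum_{\emptyset\ne I\subset\{1,\ldots,n\}}\big(\IE\partial_If(X)\big)\prod_{i\in I}x_i,
\]
where $\partial_I=\prod_{i\in I}\partial_i$. Our main result says that $f(X)$ is at least as concentrated as $f^\sharp$ is under the uniform measure.

\begin{thm}\label{thm:main}
Let $X$ be a random vector in $[-1,1]^n$ satisfying $\FOC(\sigma)$, and let $f$ be a multilinear polynomial of degree at most $d$. Then for all $p\ge2$
\begin{equation}\label{eq:main}
\norm{f(X)-\IE f(X)}_p\le\sum_{k=1}^d(Cd\sigma)^k\norm[\big]{(\IE\nabla^kf(X))[\eps^1,\ldots,\eps^k]}_p\le C_d\,\sigma^d\norm{f^\sharp(\eps)}_p,
\end{equation}
and for all $t>0$
\begin{equation}\label{eq:maintail}
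\IP\big(\abs{f(X)-\IE f(X)}>C_d\,\sigma^dt\big)\le C_d\IP\big(\abs{f^\sharp(\eps)}\ge t\big).
\end{equation}
\end{thm}

The moments of Rademacher chaos are known up to constants by work of Lata{\l}a \cite{La99} for $k=2$, Adamczak and Lata{\l}a \cite{AL12} for $k=3$, and Meller \cite{Me26} in general. For a $k$-tensor $T$ and a partition $\mathcal J=\{I_1,\ldots,I_r\}$ of $\{1,\ldots,k\}$, put
\[
\norm{T}_{\mathcal J,p}\coloneqq\sum_{s_1\in I_1,\ldots,s_r\in I_r}\ \sup\sum_{\mathbf i}T_{\mathbf i}\prod_{l=1}^rx^l_{\mathbf i_{I_l}}.
\]
Here the supremum is over arrays $x^l$ of Euclidean norm at most $\sqrt p$ such that every slice of $x^l$ obtained by fixing the index $i_{s_l}$ has Euclidean norm at most $1$. Meller's theorem states that $\norm{T[\eps^1,\ldots,\eps^k]}_p$ and $\sum_{\mathcal J}\norm{T}_{\mathcal J,p}$ agree up to factors depending on $k$. Thus \eqref{eq:main} has the following explicit form.

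\begin{cor}\label{cor:explicit}
In the situation of Theorem \ref{thm:main},
\[
\norm{f(X)-\IE f(X)}_p\le C_d\sum_{k=1}^d\sigma^k\sum_{\mathcal J}\norm{\IE\nabla^kf(X)}_{\mathcal J,p}.
\]
\end{cor}

\begin{rem*}
Dropping the restriction on the slices gives a bound of Gaussian type, in terms of $p^{\abs{\mathcal J}/2}\norm{T}_{\mathcal J}$, where $\norm{T}_{\mathcal J}$ is the supremum over all arrays of Euclidean norm at most $1$. That bound was proved by Adamczak, Kotowski, Polaczyk and Strzelecki \cite{AKPS19} for Ising models under Dobrushin's condition. It can be far from the truth. If $f^\sharp=\sum_jj^{-1}\prod_{i\in B_j}x_i$ with disjoint sets $B_j$ of size $d$, it is of order $p^{d/2}$, whereas \eqref{eq:main} is of order at most $\log p$.

The authors of \cite{AKPS19} asked for a reduction to independent signs. They obtained bounds of this kind for nonnegative definite quadratic forms in bounded random vectors with approximate tensorization of entropy, and conjectured that definiteness can be dropped (see \cite[Sections 1 and 5]{AKPS19}). Theorem \ref{thm:main} gives the reduction for all multilinear polynomials, under a weaker hypothesis.

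The map $f\mapsto f^\sharp$ changes only terms of lower degree. So every homogeneous multilinear polynomial of positive degree equals $f^\sharp$ for some $f$, which is unique up to an additive constant. For $d\le4$ these $f$ are the recentered polynomials of \cite[Theorem 1.4]{GSS18}.
\end{rem*}

Next consider the Ising model, that is, $X\in\{-1,1\}^n$ with
\begin{equation}\label{eq:ising}
\IP(X=x)\propto\exp\Big(\sum_{i<j}J_{ij}x_ix_j+\sum_ih_ix_i\Big),
\end{equation}
where $J$ is symmetric with vanishing diagonal. Here Theorem \ref{thm:main} is optimal for each individual polynomial.

\begin{thm}\label{thm:lower}
Let $X$ be given by \eqref{eq:ising}, with $\sum_j\abs{J_{ij}}\le D$ and $\abs{h_i}\le D$ for all $i$. Then for every multilinear $f$ of degree at most $d$ and all $p\ge2$
\[
\norm{f^\sharp(\eps)}_p\le C(d,D)\,\norm{f(X)-\IE f(X)}_p.
\]
If $X$ also satisfies $\FOC(\sigma)$, the two norms thus agree up to factors depending only on $d$, $D$ and $\sigma$.
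\end{thm}

No smallness of $D$ is required. The method of Theorem \ref{thm:main} also covers ferromagnets in a field, with no condition on the graph or the temperature.

\begin{thm}\label{thm:ferro}
Let $X$ be given by \eqref{eq:ising}, with $J_{ij}\ge0$ and $h_i\ge h$ for all $i,j$ and some $h\in(0,1]$. Then \eqref{eq:main} and \eqref{eq:maintail} hold with $\sigma=1/h$.
\end{thm}

There is a weaker and more classical notion of first order concentration on $\{-1,1\}^n$, the \emph{bounded differences inequality}
\begin{equation}\label{eq:BD}
\norm{g(X)-\IE g(X)}_q\le\sigma\sqrt q\,\Big(\sum_{i=1}^n\max_{x\in\{-1,1\}^n}\abs{\partial_ig(x)}^2\Big)^{1/2},\qquad q\ge2.
\end{equation}
It differs from \eqref{eq:FOC} only in the order of the sum and the maximum. It too implies concentration of all orders, but with an unavoidable logarithmic loss.

\begin{thm}\label{thm:BD}
\textup{(i)} Let $X\in\{-1,1\}^n$ satisfy \eqref{eq:BD} for all $g$. For every multilinear $f$ of degree at most $d$ and all $p\ge2$
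\[
\norm{f(X)-\IE f(X)}_p\le C_d\sum_{k=1}^d\sigma^kn^{k/2}\sqrt p\,(p+\log n)^{(k-1)/2}\max_{\abs I=k}\abs{\IE\partial_If(X)}.
\]

\textup{(ii)} Let $d\ge2$ and let $n$ be a sufficiently large power of two. There are a random vector $X\in\{-1,1\}^n$ satisfying \eqref{eq:BD} with an absolute constant, and a homogeneous multilinear polynomial $f$ of degree $d$ with coefficients in $\{0,\pm1\}$, such that $\IE\partial_If(X)=0$ for $\abs I<d$ and
\[
\norm{f(X)-\IE f(X)}_2\ge c_d\,n^{d/2}(\log n)^{(d-1)/2}.
\]
\end{thm}

In particular, \eqref{eq:BD} does not imply the Hanson--Wright inequality. The first tail bounds for polynomials of the Ising model, due to Daskalakis, Dikkala and Kamath \cite{DDK17} and Gheissari, Lubetzky and Peres \cite{GLP18}, were based on contraction in the Hamming metric. They contained logarithms, which \cite{GSS18} removed by means of a logarithmic Sobolev inequality. Theorems \ref{thm:main} and \ref{thm:BD} show that \eqref{eq:FOC} suffices to remove them and that \eqref{eq:BD} alone does not.

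\subsection{General results}\label{sec:general}
Let $p\ge2$ and let $\xi$ be a random vector in $\IR^n$ with $0<\norm{\skal{t,\xi}}_p<\infty$ for $t\ne0$. The norm
\[
\abs z_{\xi,p}\coloneqq\sup\{\skal{t,z}:\norm{\skal{t,\xi}}_p\le1\}
\]
has the $L^p$-centroid body of $\xi$ as its unit ball. We denote the corresponding distance by $\dist_{\xi,p}$, and independent copies of $\xi$ by $\xi^1,\xi^2,\ldots$.

\begin{thm}\label{thm:transfer}
Let $Y$ be a random vector in $\IR^n$ such that
\begin{equation}\label{eq:sets}
\norm{\dist_{\xi,p}(Y,A)}_{dp}\le R\quad\text{for all closed $A$ with }\IP(Y\in A)\ge1/4.
\end{equation}
Then every polynomial $f$ of degree at most $d$, multilinear or not, satisfies
\[
\norm{f(Y)-\IE f(Y)}_p\le\sum_{k=1}^d(9\sqrt d\,R)^k\norm[\big]{(\IE\nabla^kf(Y))[\xi^1,\ldots,\xi^k]}_p.
\]
\end{thm}

Theorem \ref{thm:main} will follow by taking $\xi=\eps$ and for $Y$ a noisy version of $X$. A Gaussian $\xi$ gives the following.

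\begin{cor}\label{cor:gauss}
Let $Y$ be a random vector in $\IR^n$ with $\norm{\varphi(Y)-\IE\varphi(Y)}_q\le\sigma\sqrt q$ for all $q\ge2$ and all $1$-Lipschitz $\varphi$. Then for every polynomial $f$ of degree at most $d$ and all $p\ge2$
\[
\norm{f(Y)-\IE f(Y)}_p\le C_d\sum_{k=1}^d\sigma^k\sum_{\mathcal J}p^{\abs{\mathcal J}/2}\norm{\IE\nabla^kf(Y)}_{\mathcal J}.
\]
\end{cor}

Adamczak and Wolff \cite{AW15} proved this bound assuming $\norm{\varphi(Y)-\IE\varphi(Y)}_q\le\sigma\sqrt q\,\norm{\abs{\nabla\varphi(Y)}}_q$ for all smooth $\varphi$. The hypothesis of Corollary \ref{cor:gauss} does not even imply that the support of $Y$ is connected. The case $d=2$ was known: Adamczak \cite{Ad15} derived the Hanson--Wright inequality from concentration of convex Lipschitz functions.

Finally, we turn to arbitrary functions and the difference operators of \cite{BGS19,GSS18}. Let $\mu$ be a probability measure on a product of $n$ finite sets, with support $\Omega$, and let $\mathcal I$ be a family of subsets of $\{1,\ldots,n\}$. For $f\colon\Omega\to\IR$ and $I\in\mathcal I$ put
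\[
\fh_If(x)\coloneqq\tfrac1{\sqrt2}\max\{f(y)-f(z):y,z\in\Omega\text{ agree with $x$ outside }I\}.
\]
Let $\fh^{(k)}f$ be the array $(\fh_{I_1}\cdots\fh_{I_k}f)_{I_1,\ldots,I_k\in\mathcal I}$, let $\fh=\fh^{(1)}$, and write $\norm{\fh^{(k)}f}_p$ for the $L^p(\mu)$ norm of $\abs{\fh^{(k)}f}$. This setting includes random permutations and exclusion processes.

\begin{thm}\label{thm:general}
Suppose that $\norm{g-\IE_\mu g}_q\le\sigma\sqrt q\,\norm{\fh g}_\infty$ for all $g$ and all $q\ge2$. Then for all $d\ge1$, all $f$ and all $p\ge2$
\[
\norm{f-\IE_\mu f}_p\le C_d\Big(\sum_{k=1}^{d-1}(\sigma\sqrt p)^k\norm{\fh^{(k)}f}_1+(\sigma\sqrt p)^d\norm{\fh^{(d)}f}_\infty\Big).
\]
\end{thm}

Hence on finite spaces, and up to constants depending on $d$, the general concentration result \cite[Theorem 1.5]{GSS18} is equivalent to its own case $d=1$.

\begin{rem*}
The proof of Theorem \ref{thm:transfer} joins two known devices. The first is Taylor expansion from a set on which all derivatives have typical size. It goes back to the work of Borell and of Arcones and Gin\'e on Gaussian chaos (see \cite{AG93}), and related arguments for concentrated random vectors appear in \cite{LC21,Lo24}. It leads to operator norms of random tensors, which are hard to estimate. The second is linearization by auxiliary random vectors, which \cite{AW15,ABW17} use to iterate Sobolev inequalities. Our observation is that the operator norms produced by the first device can be bounded by $L^p$ norms in the auxiliary vectors. By Fubini's theorem, only scalar polynomials of lower degree then remain.
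\end{rem*}

\subsection{Outline}
Section \ref{sec:transfer} contains the proofs of the general results. In section \ref{sec:cube} we pass from the cube to Euclidean space and prove Theorem \ref{thm:main}. Theorems \ref{thm:lower} and \ref{thm:ferro} are proved in section \ref{sec:ising}, and section \ref{sec:slice} treats slices of the cube. Section \ref{sec:BD} is devoted to Theorem \ref{thm:BD}.

\section{From first order to higher order}\label{sec:transfer}

We shall use two elementary facts repeatedly. If $m$ is a median of a random variable $U$, then
\begin{equation}\label{eq:median}
\norm{U-\IE U}_p\le2\norm{(U-m)_+}_p+2\norm{(m-U)_+}_p.
\end{equation}
If $W\ge0$, $\IP(W=0)\ge1/4$ and $q\ge2$, then $\IE W\le4^{1/q}\norm{W-\IE W}_q$, and hence
\begin{equation}\label{eq:quarter}
\norm W_q\le3\norm{W-\IE W}_q.
\end{equation}

\begin{lemma}\label{lem:linearize}
For every $k$-tensor $T$ and every $z\in\IR^n$,
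\[
\abs{T[z,\ldots,z]}\le\abs z_{\xi,p}^k\,\norm{T[\xi^1,\ldots,\xi^k]}_p.
\]
\end{lemma}

\begin{proof}
By definition, $\abs{\skal{t,z}}^p\le\abs z_{\xi,p}^p\IE\abs{\skal{t,\xi}}^p$ for all $t$. Apply this in the first argument of $T$, then in the second one with $\xi^1$ fixed, and so on.
\end{proof}

The next proposition takes the place of the Sobolev inequality. In it, the $\xi^j$ are independent of $Y$.

\begin{proposition}\label{prop:step}
Assume \eqref{eq:sets}. For every polynomial $f$ of degree at most $d$,
\[
\norm{f(Y)-\IE f(Y)}_p\le8\sqrt d\sum_{k=1}^dR^k\norm[\big]{\nabla^kf(Y)[\xi^1,\ldots,\xi^k]}_p.
\]
\end{proposition}

\begin{proof}
Taking for $A$ a large ball in \eqref{eq:sets} shows that $\IE\abs Y^{dp}<\infty$, so all norms below are finite. For $y\in\IR^n$ let
\[
N_k(y)\coloneqq\norm[\big]{\nabla^kf(y)[\xi^1,\ldots,\xi^k]}_p,\qquad n_k\coloneqq\norm{N_k(Y)}_p.
\]
The functions $N_k$ are continuous, and the $n_k$ are the norms on the right-hand side of the claim. Let $m$ be a median of $f(Y)$ and consider the closed set
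\[
A\coloneqq\{y:f(y)\le m\text{ and }N_k(y)\le2\sqrt d\,n_k\text{ for }k=1,\ldots,d\}.
\]
Since $p\ge2$, Chebyshev's inequality gives $\IP(N_k(Y)>2\sqrt d\,n_k)\le1/(4d)$. Thus $\IP(Y\in A)\ge1/4$.

Given $y\in\IR^n$, choose $y'\in A$ such that $z=y-y'$ satisfies $\abs z_{\xi,p}=\dist_{\xi,p}(y,A)$. Taylor's formula at $y'$ and Lemma \ref{lem:linearize} yield
\[
f(y)=f(y')+\sum_{k=1}^d\frac1{k!}\nabla^kf(y')[z,\ldots,z]\le m+2\sqrt d\sum_{k=1}^dn_k\dist_{\xi,p}(y,A)^k.
\]
By \eqref{eq:sets} we have $\norm{\dist_{\xi,p}(Y,A)^k}_p\le R^k$ for $k\le d$. Therefore
\[
\norm{(f(Y)-m)_+}_p\le2\sqrt d\sum_{k=1}^dR^kn_k.
\]
The same argument applies to $-f$, and \eqref{eq:median} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
We may assume $R>0$. Put $\Theta=8\sqrt d$ and, for $0\le k\le d$,
\begin{align*}
a_k&\coloneqq R^k\norm[\big]{(\IE\nabla^kf(Y))[\xi^1,\ldots,\xi^k]}_p,\\
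v_k&\coloneqq R^k\norm[\big]{(\nabla^kf(Y)-\IE\nabla^kf(Y))[\xi^1,\ldots,\xi^k]}_p.
\end{align*}
Then $v_d=0$, and we have to bound $v_0$. Fix $j<d$ and the values of $\xi^1,\ldots,\xi^j$, and apply Proposition \ref{prop:step} to the scalar polynomial $y\mapsto\nabla^jf(y)[\xi^1,\ldots,\xi^j]$. Taking $L^p$ norms with respect to $\xi^1,\ldots,\xi^j$, we obtain from Fubini's theorem and the triangle inequality
\[
v_j\le\Theta\sum_{k=j+1}^d(a_k+v_k).
\]
Downward induction on $j$ now gives $v_j\le\sum_{k>j}\Theta(1+\Theta)^{k-j-1}a_k$. Since $1+\Theta\le9\sqrt d$, the case $j=0$ is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
For a standard Gaussian vector $\xi$ we have $\abs z_{\xi,p}\le C\abs z/\sqrt p$. Applying \eqref{eq:quarter} to the Euclidean distance from $A$ gives \eqref{eq:sets} with $R=C\sigma\sqrt d$. It remains to insert Lata{\l}a's estimate \cite{La06},
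\[
\norm{T[\xi^1,\ldots,\xi^k]}_p\le C_k\sum_{\mathcal J}p^{\abs{\mathcal J}/2}\norm T_{\mathcal J},
\]
into Theorem \ref{thm:transfer}.
\end{proof}

For general difference operators there is no Taylor formula. Instead, we combine $f$ and all its differences into a single function with bounded gradient.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $u=\sigma\sqrt p$, let $m$ be a median of $f$, and let $B$ be any number with
\[
B>4d\Big(\sum_{k=1}^{d-1}u^k\norm{\fh^{(k)}f}_1+u^d\norm{\fh^{(d)}f}_\infty\Big).
\]
Define $g_0=(f-m)_+/B$ and $g_k=u^k\abs{\fh^{(k)}f}/B$ for $1\le k\le d$. Then $g_d\le1$. The triangle inequality gives $\abs{\fh g_k}\le g_{k+1}/u$ pointwise for $0\le k<d$, see \cite[Lemma 2.3]{GSS18}. Let
\[
F\coloneqq\max\Big(1,\max_{0\le k<d}g_k^{1/(d-k)}\Big),
\]
so that $g_k\le F^{d-k}$ for $0\le k\le d$. We claim that $\abs{\fh F}\le\sqrt d/u$.

Fix $x$ and $I$. Among the points of $\Omega$ which agree with $x$ outside $I$, let $y$ maximize and $z$ minimize $F$. If $F(y)=1$, then $\fh_IF(x)=0$. Otherwise $F(y)^r=g_k(y)$ for some $k<d$ and $r=d-k$. Since $F(z)^r\ge g_k(z)$ and $F(y)\ge F(x)$,
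\[
F(y)-F(z)\le\frac{F(y)^r-F(z)^r}{F(y)^{r-1}}\le\frac{g_k(y)-g_k(z)}{F(x)^{r-1}}.
\]
In both cases $(\fh_IF)^2\le\sum_{k<d}(\fh_Ig_k)^2F^{-2(d-k-1)}$ at $x$. Summing over $I$ gives
\[
\abs{\fh F}^2\le\frac1{u^2}\sum_{k=0}^{d-1}\frac{g_{k+1}^2}{F^{2(d-k-1)}}\le\frac d{u^2},
\]
as claimed.

By Markov's inequality $\mu(g_k>1)\le1/(4d)$ for $1\le k<d$, so that $\mu(F=1)\ge1/4$. The hypothesis and \eqref{eq:quarter} yield $\norm{F-1}_{dp}\le3\sigma\sqrt{dp}\,\sqrt d/u=3d$. Consequently
\[
\norm{(f-m)_+}_p\le B\norm F_{dp}^d\le(1+3d)^dB.
\]
We apply this to $-f$ as well and use \eqref{eq:median}.
\end{proof}

\section{Applications}

\subsection{Random vectors in the cube}\label{sec:cube}
We first record why the usual functional inequalities imply \eqref{eq:FOC}. A subscript $i$ refers to the conditional law of $X_i$ given the other coordinates.

\begin{lemma}\label{lem:herbst}
Let $X\in[-1,1]^n$ satisfy the modified logarithmic Sobolev inequality
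\begin{equation}\label{eq:mlsi}
\Ent(e^u)\le K\sum_{i=1}^n\IE\Cov_i(e^u,u)
\end{equation}
for all bounded $u=u(X)$. Then $X$ satisfies $\FOC(C(1+\sqrt K))$.
\end{lemma}

\begin{proof}
Let $g$ be multilinear with $\abs{\nabla g}\le1$ on $\{-1,1\}^n$. Since $\abs{\nabla g}^2$ is convex in each variable, the same bound holds on $[-1,1]^n$. The oscillation of $u=\lambda g$ in the variable $x_i$ is $2\abs{\lambda\partial_ig}$, which does not depend on $x_i$. From $(e^a-e^b)(a-b)\le(a-b)^2(e^a+e^b)/2$ we get $\Cov_i(e^u,u)\le2\lambda^2(\partial_ig)^2\IE_ie^u$. Thus $\Ent(e^{\lambda g})\le2K\lambda^2\IE e^{\lambda g}$, and Herbst's argument \cite{Le01} gives $\IE e^{\lambda(g-\IE g)}\le e^{2K\lambda^2}$ for all real $\lambda$.
\end{proof}

Both $\Ent_i(e^u)$ and $4\Var_i(e^{u/2})$ are at most $\Cov_i(e^u,u)$. Hence approximate tensorization and the logarithmic Sobolev inequality each imply \eqref{eq:mlsi}. Theorem \ref{thm:main} therefore applies to product measures (with an absolute constant), to the Ising models of \cite[Proposition 1.1]{GSS18}, and, by Wang's modified logarithmic Sobolev inequality \cite{Wa26}, to the Sherrington--Kirkpatrick model at $\beta<1/2$ with high probability over the disorder.

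To use Theorem \ref{thm:transfer} we need one half of the well-known description of the moments of Rademacher sums \cite{Hi93}. We include a short proof.

\begin{lemma}\label{lem:centroid}
For $p\ge2$ and $z\in\IR^n$ we have $\abs z_{\eps,p}\le e\max(\abs z/\sqrt p,\abs z_\infty)$.
\end{lemma}

\begin{proof}
By homogeneity, assume $\abs z\le\sqrt p$ and $\abs z_\infty\le1$. The random variable $w=\prod_i(1+z_i\eps_i)$ is nonnegative, with $\IE w=1$ and $\IE w^2=\prod_i(1+z_i^2)\le e^p$. By H\"older's inequality, $\norm w_{p/(p-1)}\le\norm w_1^{1-2/p}\norm w_2^{2/p}\le e$. Thus $\skal{t,z}=\IE w\skal{t,\eps}\le e\norm{\skal{t,\eps}}_p$ for every $t$.
\end{proof}

Even the uniform measure on $\{-1,1\}^n$ fails to have dimension-free concentration for Euclidean Lipschitz functions. We therefore add bounded noise to $X$. Call a random vector $Z$, defined jointly with $X$, a \emph{$b$-smoothing} of $X$ if
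\begin{enumerate}
\item[(a)] $Z\in[-b,b]^n$, the coordinates of $Z$ are independent given $X$, and $\IE(Z\mid X)=X$;
\item[(b)] $\norm{\varphi(Z)-\IE\varphi(Z)}_q\le b\sqrt q$ for all $q\ge2$ and all $1$-Lipschitz $\varphi\colon\IR^n\to\IR$.
\end{enumerate}

\begin{proposition}\label{prop:smoothing}
If $X$ satisfies $\FOC(\sigma)$, then it has a $C\sigma$-smoothing.
\end{proposition}

\begin{proof}
Given $X=x$, let $Y_1,\ldots,Y_n$ be independent, where $Y_i$ has the density
\[
\pi_{x_i}(y)=\frac12+\frac{x_iy}4\ge\frac14,\qquad y\in[-1,1].
\]
Then $\IE(Y\mid X)=X/6$, so that $Z=6Y$ satisfies (a) for $b\ge6$.

Let $\varphi$ be $1$-Lipschitz. By uniform approximation we may assume that it is smooth. The function
\[
g(x)\coloneqq\int_{[-1,1]^n}\varphi(y)\prod_j\pi_{x_j}(y_j)\,dy
\]
is multilinear, and $g(X)=\IE(\varphi(Y)\mid X)$. Integration by parts in $y_i$ gives
\[
\partial_ig(x)=\int\varphi(y)\,\frac{y_i}4\prod_{j\ne i}\pi_{x_j}(y_j)\,dy=\int\partial_i\varphi(y)\,\frac{1-y_i^2}8\prod_{j\ne i}\pi_{x_j}(y_j)\,dy.
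\]
For $x\in[-1,1]^n$ we have $(1-y_i^2)/8\le\pi_{x_i}(y_i)$. By the Cauchy--Schwarz inequality,
\[
\abs{\nabla g(x)}^2\le\int\abs{\nabla\varphi(y)}^2\prod_j\pi_{x_j}(y_j)\,dy\le1.
\]
Hence $\norm{g(X)-\IE g(X)}_q\le\sigma\sqrt q$.

The quantile function of $\pi_{x_i}$ is $4$-Lipschitz. Given $X$, the vector $Y$ is therefore a $2$-Lipschitz image of a standard Gaussian vector, and Gaussian concentration gives $\norm{\varphi(Y)-g(X)}_q\le C\sqrt q$. Adding the two estimates and using $\sigma\ge1$ proves (b).
\end{proof}

The following reverse inequality will be used both to return from decoupled chaos to $f^\sharp$ and to prove Theorem \ref{thm:lower}.

\begin{lemma}\label{lem:reverse}
Let $\zeta\in\{-1,1\}^n$ have independent coordinates with $\abs{\IE\zeta_i}\le1-\kappa$, where $\kappa>0$. For every multilinear $f$ of degree at most $d$ and all $p\ge2$,
\[
\norm{\skal{\nabla f(\zeta),\eps}}_p\le C_d\,\kappa^{-1}\norm{f(\zeta)}_p.
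\]
\end{lemma}

\begin{proof}
Let $w(s,t)=(1-s)\zeta+s\IE\zeta+\kappa t\eps$. Then $Q(s,t)=f(w(s,t))$ is a polynomial in $(s,t)$ of degree at most $d$ with random coefficients. For $s\in[1/2,1]$ and $t\in[0,1/2]$, the coordinates of $w(s,t)$ are independent, lie in $[-1,1]$ and have means $\IE\zeta_i$. Given $(\zeta,\eps)$, draw independent signs $\zeta_i'$ with means $w_i(s,t)$. Then $\zeta'$ has the law of $\zeta$, and $Q(s,t)=\IE(f(\zeta')\mid\zeta,\eps)$. So $\norm{Q(s,t)}_p\le\norm{f(\zeta)}_p$ on this square.

By Lagrange interpolation, each coefficient of $Q$ is a linear combination, with weights depending only on $d$, of the values of $Q$ on a fixed $(d+1)\times(d+1)$ grid in the square. The coefficient of $s^0t^1$ is $\kappa\skal{\nabla f(\zeta),\eps}$.
\end{proof}

Inequalities of this type can be iterated. Suppose that a random vector $X$ satisfies $\norm{\skal{\nabla f(X),\eps}}_p\le\Lambda\norm{f(X)}_p$ for all multilinear $f$ of degree at most $d$. Apply this to $f-\IE f(X)$, then to $\skal{\nabla f,\eps^1}$ with $\eps^1$ fixed, and so on. Together with Jensen's inequality, this gives for $k\ge1$
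\begin{equation}\label{eq:iterate}
\norm[\big]{(\IE\nabla^kf(X))[\eps^1,\ldots,\eps^k]}_p\le\Lambda^k\norm{f(X)-\IE f(X)}_p.
\end{equation}

\begin{proposition}\label{prop:domination}
If $X\in[-1,1]^n$ has a $b$-smoothing with $b\ge1$, then \eqref{eq:main} and \eqref{eq:maintail} hold with $\sigma=b$.
\end{proposition}

\begin{proof}
Let $Z$ be the smoothing and let $A$ be closed with $\IP(Z\in A)\ge1/4$. Let $\delta$ be the Euclidean distance from $Z$ to $A\cap[-b,b]^n$. By (b) and \eqref{eq:quarter}, $\norm\delta_{dp}\le3b\sqrt{dp}$. Lemma \ref{lem:centroid} gives
\[
\dist_{\eps,p}(Z,A)\le e\,(\delta/\sqrt p+2b).
\]
So $Z$ satisfies \eqref{eq:sets} with $\xi=\eps$ and $R=5eb\sqrt d$.

By (a), $\IE(g(Z)\mid X)=g(X)$ for every multilinear $g$. In particular,
\[
\IE\nabla^kf(Z)=\IE\nabla^kf(X)\quad\text{and}\quad\norm{f(X)-\IE f(X)}_p\le\norm{f(Z)-\IE f(Z)}_p.
\]
Theorem \ref{thm:transfer} now yields the first inequality in \eqref{eq:main}. For the second one, note that $\IE f^\sharp(\eps)=0$ and
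\begin{equation}\label{eq:sharp}
\IE\nabla^kf^\sharp(\eps)=\nabla^kf^\sharp(0)=\IE\nabla^kf(X),\qquad k\ge1.
\end{equation}
It thus suffices to apply Lemma \ref{lem:reverse} and \eqref{eq:iterate} to $f^\sharp$ and the uniform measure.

The tail bound follows by a standard argument. Let $V=f^\sharp(\eps)$ and $U=(f(X)-\IE f(X))/(C_db^d)$, so that $\norm U_p\le\norm V_p$ for all $p\ge2$. We may assume $V\not\equiv0$. By hypercontractivity \cite[Chapters 9 and 10]{OD14} there is $K=K(d)\ge1$ with $\norm V_{2p}\le K\norm V_p$ for all $p\ge2$. (Apply it to each homogeneous part of $V$. By interpolating $t\mapsto f^\sharp(t\eps)$ on $[0,1]$, each part has $L^p$ norm at most $C_d\norm V_p$.) The inequalities of Paley--Zygmund and Markov give
\[
\IP(\abs V\ge\norm V_p/2)\ge(1-2^{-p})^2K^{-2p}\ge(2K^2)^{-p}\ge\IP(\abs U>2K^2\norm V_p).
\]
If $\norm V_2\le2t<\norm V_\infty$, we choose $p$ with $\norm V_p=2t$ and obtain $\IP(\abs U>4K^2t)\le\IP(\abs V\ge t)$. If $2t\ge\norm V_\infty$, then $\abs U\le2t$ almost surely. If $2t<\norm V_2$, then $\IP(\abs V\ge t)\ge(2K^2)^{-2}$. In each case \eqref{eq:maintail} follows.
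\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Propositions \ref{prop:smoothing} and \ref{prop:domination}.
\end{proof}

\begin{rem*}
For given $d$ and $p$, the proof of \eqref{eq:main} uses \eqref{eq:FOC} only for $q=dp$. So sub-Gaussian tails are not essential: \eqref{eq:main} holds for every random vector in $[-1,1]^n$, with $\sigma\ge1$ any constant for which \eqref{eq:FOC} is true at this single exponent.
\end{rem*}

\subsection{Ising model}\label{sec:ising}
The lower bound is reduced to Lemma \ref{lem:reverse} by means of the random bonds of Edwards and Sokal \cite{ES88}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Given $X=x$, declare each pair $\{i,j\}$ closed with probability $\exp(-\abs{J_{ij}}-J_{ij}x_ix_j)$ and open otherwise, independently of the other pairs. Let $\omega$ be the set of open pairs and $S$ the set of sites contained in no open pair. Then
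\[
r_i(X)\coloneqq\IP(i\in S\mid X)\ge e^{-2D}.
\]
A closed pair contributes the factor $e^{-\abs{J_{ij}}}$ to the joint weight of $(x,\omega)$, and this factor does not depend on $x$. Hence, given $\omega$ and $(X_j)_{j\notin S}$, the spins $X_i$, $i\in S$, are independent with means $\tanh h_i$. Lemma \ref{lem:reverse}, applied conditionally with $\kappa=1-\tanh D$, gives
\[
\norm[\Big]{\sum_{i\in S}\eps_i\partial_if(X)}_p\le C_d\,\kappa^{-1}\norm{f(X)}_p.
\]
Taking the conditional expectation given $(X,\eps)$ and then using the contraction principle for the signs, we see that the left-hand side is at least
\[
\norm[\Big]{\sum_{i=1}^nr_i(X)\eps_i\partial_if(X)}_p\ge e^{-2D}\norm{\skal{\nabla f(X),\eps}}_p.
\]
Thus \eqref{eq:iterate} holds with $\Lambda=C_de^{2D}/\kappa$. On the other hand, Theorem \ref{thm:main} for the uniform measure and \eqref{eq:sharp} show that
\[
\norm{f^\sharp(\eps)}_p\le C_d\sum_{k=1}^d\norm[\big]{(\IE\nabla^kf(X))[\eps^1,\ldots,\eps^k]}_p.
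\]
Together these estimates prove the theorem.
\end{proof}

\begin{exa*}
First order concentration does not require rapid mixing. Consider the Curie--Weiss model, $J_{ij}=\beta/n$ for $i\ne j$ and $h_i=h>0$. By the Hubbard--Stratonovich transformation, the spins are independent with mean $\tanh W$ given a random variable $W$ whose density is proportional to $e^{-nV}$, where
\[
V(w)=\frac{(w-h)^2}{2\beta}-\log\cosh w.
\]
We have $V(w)<V(-w)$ for $w>0$, and $V'$ is strictly convex on $[0,\infty)$ with $V'(0)<0$. So $V$ has a unique global minimizer $w_*$, it is nondegenerate, and $V(w)-V(w_*)\ge c(\beta,h)(w-w_*)^2$. It follows that $\norm{W-w_*}_q\le C(\beta,h)\sqrt{q/n}$. If $\abs{\nabla g}\le1$ on the cube, then $\IE(g(X)\mid W)=g(\tanh W,\ldots,\tanh W)$ is a $\sqrt n$-Lipschitz function of $W$. Combined with Lemma \ref{lem:herbst} for the conditional product measure, this gives $\FOC(\sigma)$ with $\sigma=\sigma(\beta,h)$. For $\beta>1$ and small $h$, however, $V$ has a second local minimum, and the spectral gap of the Gibbs sampler is well known to be exponentially small in $n$.
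\end{exa*}

For general ferromagnets we construct a smoothing directly. As in the work of Bauerschmidt and Bodineau \cite{BB19}, the idea is to pass to a continuous field whose law is uniformly log-concave. Here the field also has to be bounded. Write $\Lambda_X(\theta)=\log\IE e^{\skal{\theta,X}}$, so that $\nabla^2\Lambda_X(\theta)$ is the covariance matrix of $X$ in the additional external field $\theta$.

\begin{lemma}\label{lem:cov}
Let $X\in\{-1,1\}^n$ and $\rho\in(0,1]$. If $\nabla^2\Lambda_X(\theta)$ has operator norm at most $1/(2\rho^2)$ for all $\theta\in[-\rho,\rho]^n$, then $X$ has a $C/\rho$-smoothing.
\end{lemma}

\begin{proof}
Given $X=x$, let the $Y_i$ be independent with densities proportional to $\exp(-y^2/2+\rho x_iy)$ on $[-1,1]$. By symmetry, the normalizing constant does not depend on $x_i$, and $\IE(Y\mid X)=\kappa X$ with
\[
\kappa=\frac{\int_{-1}^1y\sinh(\rho y)e^{-y^2/2}\,dy}{\int_{-1}^1\cosh(\rho y)e^{-y^2/2}\,dy}\ge\frac\rho8.
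\]
The density of $Y$ on $[-1,1]^n$ is proportional to $e^{-V}$ with $V(y)=\abs y^2/2-\Lambda_X(\rho y)$. By assumption $\nabla^2V\ge\frac12\mathrm{Id}$ on this convex set. Such a measure satisfies $\norm{\varphi(Y)-\IE\varphi(Y)}_q\le C\sqrt q$ for all $1$-Lipschitz $\varphi$, see \cite{BL00}. We take $Z=Y/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ferro}]
We use the inequalities of Griffiths and of Griffiths, Hurst and Sherman \cite{GHS70}. They state that in a ferromagnet with nonnegative fields the means and covariances of the spins are nonnegative, and that all second partial derivatives of the means with respect to the fields are nonpositive.

Let $\rho=h/2$ and $\theta\in[-\rho,\rho]^n$. Let $m_i(t)$ be the mean of the $i$-th spin in the fields $(h_j+\theta_j+t)_j$. These fields are nonnegative for $t\ge-h/2$, so on this range $m_i$ is concave with values in $[0,1]$. Therefore
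\[
\sum_j\partial_i\partial_j\Lambda_X(\theta)=m_i'(0)\le\frac{m_i(0)-m_i(-h/2)}{h/2}\le\frac2h.
\]
The matrix $\nabla^2\Lambda_X(\theta)$ is symmetric with nonnegative entries, so its operator norm is at most $2/h\le1/(2\rho^2)$. Lemma \ref{lem:cov} and Proposition \ref{prop:domination} complete the proof.
\end{proof}

\subsection{Slices of the cube}\label{sec:slice}
The single-site Gibbs sampler does not move at all on a slice, but Lemma \ref{lem:cov} still applies.

\begin{cor}
Let $X$ be uniformly distributed on the vectors in $\{-1,1\}^n$ with exactly $r$ positive coordinates. Then \eqref{eq:main} and \eqref{eq:maintail} hold with an absolute constant $\sigma$, for all $n$ and $r$.
\end{cor}

\begin{proof}
In any external field $\theta$, two distinct spins are nonpositively correlated. Indeed, this amounts to Newton's inequality $e_{r-2}e_r\le e_{r-1}^2$ for the elementary symmetric polynomials in the weights $e^{2\theta_l}$ of the other $n-2$ sites. As $\sum_iX_i$ is constant, each row of $\nabla^2\Lambda_X(\theta)$ sums to zero. Its absolute row sums, and hence its operator norm, are thus at most $2$. Apply Lemma \ref{lem:cov} with $\rho=1/2$ and Proposition \ref{prop:domination}.
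\end{proof}

\section{The bounded differences inequality}\label{sec:BD}

The upper bound in Theorem \ref{thm:BD} follows the pattern of Proposition \ref{prop:step}, with a union bound in place of Lemma \ref{lem:linearize}. A related induction was used for contracting Ising models in \cite{GLP18}.

\begin{proof}[Proof of Theorem \ref{thm:BD} (i)]
Let $M_k(x)=\max_{\abs I=k}\abs{\partial_If(x)}$ and $\alpha_k=\max_{\abs I=k}\abs{\IE\partial_If(X)}$. If $x,x'\in\{-1,1\}^n$ are at Hamming distance $r$, then Taylor's formula gives
\[
f(x)-f(x')\le\sum_{k=1}^d(2r)^kM_k(x').
\]
Let $m$ be a median of $f(X)$, and let $A$ be the set on which $f\le m$ and $M_k\le4d\IE M_k(X)$ for all $k$. It has probability at least $1/4$. By \eqref{eq:BD} and \eqref{eq:quarter}, the Hamming distance from $X$ to $A$ has $L^{dp}$ norm at most $3\sigma\sqrt{ndp}$. Treating $-f$ in the same way, we get from \eqref{eq:median}
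\begin{equation}\label{eq:hamming}
\norm{f(X)-\IE f(X)}_p\le C_d\sum_{k=1}^d(\sigma\sqrt{np})^k\IE M_k(X).
\end{equation}

We now use induction on $d$. Put $\ell=2+\log n$. There are at most $n^k$ sets of size $k$, so the induction hypothesis with exponent $\ell$ gives
\[
\IE M_k(X)\le e^k\max_{\abs I=k}\norm{\partial_If(X)}_\ell\le C_d\sum_{j=k}^d(\sigma\sqrt{n\ell})^{j-k}\alpha_j.
\]
For $k=d$ this is trivial, which also starts the induction. It remains to insert this bound into \eqref{eq:hamming} and to note that $p^{k/2}\ell^{(j-k)/2}\le\sqrt p\,(p+\log n)^{(j-1)/2}$ for $1\le k\le j$.
\end{proof}

For the lower bound we bias a few spins, chosen where the corresponding partial derivatives of $f$ are unusually large. The number of affected spins is of order $\sqrt n$, which is too small to violate \eqref{eq:BD}.

\begin{proof}[Proof of Theorem \ref{thm:BD} (ii)]
\emph{The measure.} Let $m=n/2$ and let $H$ be an $m\times m$ Hadamard matrix, so that $H_{ij}=\pm1$ and $H/\sqrt m$ is orthogonal. Let $s$ be uniform on $\{-1,1\}^m$ and $u=Hs/\sqrt m$. Each $u_i$ is a normalized sum of $m$ independent signs. Put
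\[
L=\tfrac14\sqrt{\log m},\qquad\lambda=\IE(u_1-L)_+,\qquad a=\frac1{\lambda\sqrt m},\qquad b_i=\min\big(1,a(u_i-L)_+\big).
\]
By the moderate deviation asymptotics for the binomial distribution, $\lambda\ge\IP(u_1\ge L+1)=m^{-1/32+o(1)}$. For large $m$ we therefore have $a\le m^{-1/4}$, and
\begin{equation}\label{eq:bias}
\IE b_i\ge a\lambda-\IE u_i\mathbf 1_{\{u_i>m^{1/4}\}}\ge\frac1{2\sqrt m}.
\end{equation}
Let $\eta$ be a uniform sign independent of $s$. Given $(s,\eta)$, let $x_1,\ldots,x_m$ be independent signs with means $\eta b_i$. We set $X=(x,s)$.

\emph{The bounded differences inequality.} Let $g$ be multilinear and such that the sum on the right-hand side of \eqref{eq:BD} equals $1$. Let $c_i$ be the maximum of $\abs{\partial g/\partial x_i}$ on the cube, so that $\sum_ic_i^2\le1$. Write
\[
g(x,s)=\big(g(x,s)-g(\eta b,s)\big)+\big(g(\eta b,s)-g(0,s)\big)+g(0,s).
\]
By the bounded differences inequality for independent variables, applied given $(s,\eta)$, the first term has $L^q$ norm at most $C\sqrt q$. By the same inequality, so does the third term after centering. The absolute value of the second term is at most
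\[
W(s)\coloneqq a\sum_{i=1}^mc_i(u_i-L)_+.
\]
As a function on $\IR^m$, $W$ is convex and $a$-Lipschitz, because $H/\sqrt m$ is orthogonal. Moreover $\IE W=m^{-1/2}\sum_ic_i\le1$. Talagrand's concentration inequality for convex Lipschitz functions of independent signs \cite{Le01} gives $\norm W_q\le C\sqrt q$. Thus \eqref{eq:BD} holds with an absolute constant.

\emph{The polynomial.} Let $k=d-1$, let $e_k$ be the $k$-th elementary symmetric polynomial, and put
\[
f(x,s)=\sum_{i=1}^mx_i\,e_k(H_{i1}s_1,\ldots,H_{im}s_m).
\]
It is homogeneous of degree $d$ with coefficients in $\{0,\pm1\}$. Let $\abs I<d$. If $I$ contains no $x$-variable, then $\partial_If$ is linear in $x$ and has mean zero, since $\IE(x\mid s)=0$. Otherwise $\partial_If$ is either zero or a homogeneous multilinear polynomial of positive degree in $s$, and again has mean zero.

Let $y\in\{-1,1\}^m$ have sum $v\sqrt m$ with $v\ge1$. Its power sums $P_j$ equal $v\sqrt m$ for odd $j$ and $m$ for even $j$. In the identity
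\[
k!\,e_k(y)=\sum_{\pi\in S_k}\operatorname{sgn}(\pi)\prod_{\gamma\text{ cycle of }\pi}P_{\abs\gamma},
\]
the identity permutation contributes $v^km^{k/2}$. Every other permutation has at most $k-2$ odd cycles and contributes at most $v^{k-2}m^{k/2}$ in absolute value. Hence $e_k(y)\ge v^km^{k/2}/(2\,k!)$ whenever $v^2\ge2\,k!$.

We apply this with $y=(H_{ij}s_j)_j$ and $v=u_i$ on the event $\{b_i>0\}=\{u_i>L\}$. For large $m$, \eqref{eq:bias} then gives
\[
\norm{f(X)}_2\ge\IE\eta f(X)=\sum_{i=1}^m\IE b_i\,e_k(H_{i1}s_1,\ldots,H_{im}s_m)\ge\frac{m^{d/2}L^{d-1}}{4\,(d-1)!}.
\]
Since $\IE f(X)=0$, this is the claim.
\end{proof}

\end{document}
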